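# Which Mediators Can Two Parties Do Without? A Rank Formula for Complete Fairness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite two-party functionalities can be computed with full security, and hence with complete fairness. The functionality may be randomized, may have any finite range, and may give the parties different outputs. Let $P$ be its matrix of probabilities and let $P_A,P_B$ be the matrices of its two marginals. Assuming oblivious transfer, a fully secure protocol exists if and only if
$$\operatorname{rank}P=\operatorname{rank}P_A+\operatorname{rank}P_B-1 .$$
The same identity characterizes the two-player mediators that cheap talk can replace in every finite Bayesian game. The proof rests on a new protocol in which the parties' decoy outputs are slightly correlated. It also yields complete characterizations for polynomial-size domains, for three-party functionalities with solitary output, and for multiparty computation with half of the parties corrupted.

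## 1. Introduction

Halpern and Pass [HP] ask when a trusted mediator can be replaced by cheap talk. They show that replacing it in all games is equivalent to a variant of secure computation. This equivalence does not say *which* mediators can be replaced.

With an honest majority and broadcast, every efficient functionality can be computed securely [GMW, RB]. With two players the obstacle is fairness: a player may stop talking as soon as she knows her output. Halpern and Pass get around this by restricting the games, for instance to games with punishment, as did Dodis, Halevi and Rabin [DHR]. Without such restrictions, one faces the problem of characterizing complete fairness, open since the work of Gordon, Hazay, Katz and Lindell [GHKL] in 2008.

### 1.1 Previous results

Cleve [Cl] proved that two parties cannot toss a fair coin: every $r$-round protocol can be biased by $\Omega(1/r)$. Inverse-polynomial error is achievable for every finite functionality [GK]. Gordon et al. [GHKL] discovered that negligible error is achievable for some nontrivial functions.

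Agrawal and Prabhakaran [AP] settled functionalities without inputs. Asharov, Lindell and Rabin [ALR] and Makriyannis [M] extended Cleve's impossibility to further functions. Asharov [A] extended the positive results.

The best characterization for functions with inputs is due to Asharov, Beimel, Makriyannis and Omri [ABMO]. It covers functions that give **the same single bit** to both parties. They left a gap even when each party receives its own bit. Daza and Makriyannis [DM] gave a protocol framework for arbitrary finite functions and left the characterization open.

A related problem concerns *solitary output*, where only one party receives an output. Halevi et al. [HIKMR] showed that full security can be impossible even then. Alon, Omri and Venkitasubramaniam [AOV] characterized the three-party Boolean case in which the receiver has no input. Alon, Saldman and Omri [ASO] analyzed a family of protocols for the Boolean case in which all three parties have inputs.

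### 1.2 New results

A *finite two-party functionality*, or mediator, $f$ takes $x\in X$ from Alice and $y\in Y$ from Bob. With probability $P(a,b|x,y)$ it returns $a\in A$ to Alice and $b\in B$ to Bob. The four sets are finite and the probabilities are rational. Define three matrices:

| Matrix | Rows | Columns | Entry |
|---|---|---|---|
| $P$ | $(x,a)$ | $(y,b)$ | $P(a,b\mid x,y)$ |
| $P_A$ | $(x,a)$ | $y$ | $\sum_b P(a,b\mid x,y)$ |
| $P_B$ | $x$ | $(y,b)$ | $\sum_a P(a,b\mid x,y)$ |

All protocol constructions below assume oblivious transfer. All impossibility results are unconditional.

**Theorem 1.** *For a finite two-party functionality $f$, the following are equivalent.*

1. *$f$ has a fully secure protocol.*
2. *$\operatorname{rank}P=\operatorname{rank}P_A+\operatorname{rank}P_B-1$.*
3. *Cheap talk implements $f$ in every finite Bayesian game in which obeying $f$ is a Nash equilibrium.*

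*If these hold, one protocol works for all such games. It consists of one secure computation with abort followed by $r$ exchanges, and its error is $2^{-\Omega(r)}$ plus a negligible term. If they fail, every $r$-round protocol has error $\Omega(1/r)$, and (3) fails in one explicit game.*

For example, if both parties get the same deterministic output, then $\operatorname{rank}P$ is the sum of the ranks of the indicator matrices of the output values. For $\max(x,y)$ on $\{1,\dots,N\}$, both sides of (2) equal $2N-1$. For the three-valued comparison of $x$ and $y$, they are $3N-2$ and $2N-1$, so that function is unfair for $N\ge2$.

Write $\|M\|$ for the largest absolute value of an entry of $M$. Call a family $(f_n)$ *polynomial-size* if its table is computable in time $\mathrm{poly}(n)$ and its nonzero probabilities are at least $1/\mathrm{poly}(n)$. Here $n$ is also the security parameter.

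**Theorem 2.** *A polynomial-size two-party family has a fully secure protocol if and only if there are matrices $G_n,H_n$ with polynomially bounded entries such that $\|P-P_AG_n-H_nP_B\|$ is negligible.*

Next let Alice, Bob and Carol hold $x,y,z$, and let only Carol receive the possibly random output $f(x,y,z)\in O$. Fix $z$. An *Alice-move* is a triple $\xi=(x',z',\varphi)$ with $\varphi:O\to O$. Put
$$V_\xi(b|y)=\Pr[\varphi(f(x',y,z'))=b].$$
Identify $x$ with the move $(x,z,\mathrm{id})$. Call a move *admissible* if it has positive $s$-weight in some pair of probability distributions $(s,\lambda)$ satisfying
$$\sum_\xi s(\xi)V_\xi=\sum_{x\in X}\lambda(x)V_x. \tag{1}$$
Let $V^z$ be the matrix whose rows are the admissible $V_\xi$, with columns indexed by $(y,b)$. Define Bob-moves $\eta=(y',z',\varphi)$ and their laws $U_\eta(a|x)$ symmetrically, and let $U^z$ have the admissible ones as columns. Finally, put
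$$P^z(a,b|x,y)=\mathbf 1[a=b]\,\Pr[f(x,y,z)=a].$$

**Theorem 3.** *A finite three-party solitary-output functionality has a protocol that is fully secure against up to two corruptions if and only if, for every $z$, the equation $P^z=U^zG+HV^z$ has a solution $G,H$. This is decidable by linear programming.*

**Theorem 4.** *A finite $2k$-party functionality has a protocol that is fully secure against up to $k$ corruptions if and only if every partition of the parties into two sets of size $k$ induces a two-party functionality satisfying the rank identity.*

### 1.3 The idea

The impossibility half of Theorem 1 is essentially Cleve's argument, as extended in [AP, M, DM]. Our main contribution is a protocol for every case that this argument does not exclude.

As in [GHKL], the parties receive decoy outputs until a hidden, geometrically distributed round, and true outputs afterwards. In the hidden round Alice is one step ahead. The protocols of [ABMO, DM] compensate by changing the values near that round. Such a change must itself be a probability distribution, which limits what it can do.

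We compensate in all the decoy rounds instead. Given that the hidden round has not yet passed, it is the current round with probability only $\varepsilon$. Alice's advantage can therefore be cancelled by an $O(\varepsilon)$ perturbation of the *joint* law of the two decoys. A small perturbation may have negative coefficients, so the positivity constraints disappear and only linear equations remain. The perturbation leaves both marginals unchanged, so it leaks nothing.

## 2. Model and standard tools

We use the standard stand-alone model [Can, Gol]. The network is synchronous, with private channels and no trusted setup. With more than two parties it also has broadcast. The adversary is static, malicious, non-uniform and polynomial-time. It is also *rushing*: in each round it may read its incoming messages before sending its own.

In the ideal process, each party submits an input to a trusted party, which replaces missing or invalid inputs by defaults. The trusted party samples the outputs and delivers all of them. A polynomial-time protocol is *fully secure* if every real adversary has an efficient ideal simulator such that the joint outputs of the adversary and the honest parties are computationally indistinguishable in the two processes. This must hold for all inputs and auxiliary inputs, and also when nobody is corrupted. We may assume that honest outputs always lie in the output alphabets.

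We use the following known results.

- Assuming oblivious transfer, every efficient functionality can be computed with *identifiable abort* against any number of corruptions [GMW, Gol, CL]. This means that the adversary, after seeing its outputs, may cancel the honest outputs by naming a corrupted party.
- An ideal call to such a functionality can be replaced by its protocol [Can].
- With an honest majority and broadcast, every efficient functionality has a fully secure protocol [GMW, RB].
- Oblivious transfer implies one-way functions, and hence signatures [Rom].

We ignore the exponentially small error of sampling rational distributions with fair coins.

In a *finite Bayesian game* for $f$, Alice's type consists of $x$ and possibly further information, and likewise for Bob. The prior is arbitrary, and utilities depend on types and actions. *Obeying* $f$ means reporting $x$, respectively $y$, and playing the value returned. A pair of polynomial-time interactive machines *implements* $f$ in the game if:

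- on every type profile, its action distribution is negligibly close to that of $f$; and
- no polynomial-time unilateral deviation gains more than a negligible amount.

This is the computational-equilibrium notion of [DHR, HP], with no charge for polynomial-time computation.

## 3. Splitting

To treat all four theorems together, we work slightly more generally. A *system* consists of a two-party functionality $P$ and two finite menus:

- distributions $U_\eta(\cdot|x)$ on $A$, indexed by $\eta\in\mathcal Y\supseteq Y$, with $U_y(a|x)=\sum_bP(a,b|x,y)$;
- distributions $V_\xi(\cdot|y)$ on $B$, indexed by $\xi\in\mathcal X\supseteq X$, with $V_x(b|y)=\sum_aP(a,b|x,y)$.

Think of $\xi$ as a move available to Alice's simulator, and of $\eta$ as a move available to Bob's. Let $U$ be the matrix with columns $U_\eta$, and $V$ the matrix with rows $V_\xi$. The *standard system* has $\mathcal X=X$ and $\mathcal Y=Y$, so $U=P_A$ and $V=P_B$.

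The system *splits* if $P=UG+HV$ for some real matrices $G,H$. In coordinates,
$$P(a,b|x,y)=\sum_\eta U_\eta(a|x)\,G(\eta,b|y)+\sum_\xi H(\xi,a|x)\,V_\xi(b|y).$$

**Lemma 5.**

*(a) A system splits if and only if $\alpha^{\mathsf T}P\beta=0$ whenever $\alpha^{\mathsf T}U=0$ and $V\beta=0$.*

*(b) The standard system splits if and only if the rank identity holds.*

*Proof.* (a) Necessity is immediate. Conversely, the condition says that $P$ maps $\ker V$ into the column space $\operatorname{col}U$. Let $\Pi$ be a projection onto $\operatorname{col}U$. Then $\Pi P=UG$ for some $G$. The matrix $(I-\Pi)P$ vanishes on $\ker V$, so it equals $HV$ for some $H$.

(b) Define $(Sv)(x)=\sum_av(x,a)$, so that $SP=P_B$. The space
$$C=P(\ker P_B)=\operatorname{col}P\cap\ker S$$
has dimension $\operatorname{rank}P-\operatorname{rank}P_B$.

Each column of $P_A$ is a sum of columns of $P$, and $S$ maps it to the all-ones vector. Hence $C\cap\operatorname{col}P_A$ has dimension $\operatorname{rank}P_A-1$. By (a), the system splits exactly when $C\subseteq\operatorname{col}P_A$, that is, when these two dimensions agree. ∎

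For rational data, $G,H,\alpha,\beta$ can be taken rational. In the standard system, $\alpha$ and $\beta$ are centered versions of the *locking strategies* of [DM].

## 4. The protocol

### 4.1 Correlated decoys

Fix strictly positive distributions $\mu$ on $\mathcal X$ and $\nu$ on $\mathcal Y$. For the standard system, take them uniform. Put
$$\bar U=\sum_\eta\nu(\eta)U_\eta,\qquad \bar V=\sum_\xi\mu(\xi)V_\xi .$$

**Lemma 6.** *Suppose $\|P-UG-HV\|\le\delta$. Let $L\ge2$ bound $\|G\|$, $\|H\|$ and the sizes of $A,B,\mathcal X,\mathcal Y$. Suppose all nonzero values of $\mu,\nu,\bar U,\bar V$ are at least $1/L$. Put $\varepsilon=1/(10L^5)$. Then there are probability distributions*

- *$J_y$ on $\mathcal Y\times B$, with marginals $\nu$ and $\bar V(\cdot|y)$, and*
- *$K_x$ on $\mathcal X\times A$, with second marginal $\bar U(\cdot|x)$,*

*such that for all $x,y,a,b$ the following two quantities differ by at most $\delta$:*
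$$\varepsilon\,U_y(a|x)\bar V(b|y)+(1-\varepsilon)\sum_\eta J_y(\eta,b)\,U_\eta(a|x), \tag{2}$$
$$\varepsilon\,P(a,b|x,y)+(1-\varepsilon)\sum_\xi K_x(\xi,a)\,V_\xi(b|y). \tag{3}$$

*Proof.* If $\bar U(a|x)=0$, then row $(x,a)$ of both $U$ and $P$ is zero. Set that row of $H$ to zero. Likewise, set column $(y,b)$ of $G$ to zero when $\bar V(b|y)=0$. Each entry of $P-UG-HV$ is unchanged or becomes zero.

Define
$$G_1(\eta,b|y)=G(\eta,b|y)-\bar V(b|y)\sum_{b'}G(\eta,b'|y),$$
$$H_1(\xi,a|x)=H(\xi,a|x)-\mu(\xi)\sum_{\xi'}H(\xi',a|x).$$
Then $\sum_bG_1=0$ and $\sum_\xi H_1=0$. Apply the operation $F(b)\mapsto F(b)-\bar V(b|y)\sum_{b'}F(b')$ to the approximate splitting. This gives, with error at most $2L\delta$,
$$P(a,b|x,y)-U_y(a|x)\bar V(b|y)\approx\sum_\eta U_\eta(a|x)G_1(\eta,b|y)+\sum_\xi H_1(\xi,a|x)V_\xi(b|y). \tag{4}$$

Put
$$g(b|y)=\sum_\eta G_1(\eta,b|y),\qquad h(\xi|x)=\mathbf 1[\xi=x]-\mu(\xi)-\sum_aH_1(\xi,a|x).$$
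Then $\sum_bg=0$ and $\sum_\xi h=0$. Summing (4) over $a$ gives
$$g(b|y)\approx\sum_\xi h(\xi|x)V_\xi(b|y),$$
with error at most $2L^2\delta$. Therefore (4) holds, with error at most $4L^2\delta$, when $G_1,H_1$ are replaced by
$$G_2(\eta,b|y)=G_1(\eta,b|y)-\nu(\eta)g(b|y),$$
$$H_2(\xi,a|x)=H_1(\xi,a|x)+\bar U(a|x)h(\xi|x).$$
These satisfy $\sum_\eta G_2=\sum_bG_2=\sum_\xi H_2=0$. Their entries are at most $5L^3$ in absolute value. Moreover, $G_2$ vanishes wherever $\bar V$ does, and $H_2$ vanishes wherever $\bar U$ does.

With $\theta=\varepsilon/(1-\varepsilon)\le1/(5L^5)$, define
$$J_y(\eta,b)=\nu(\eta)\bar V(b|y)+\theta\,G_2(\eta,b|y),$$
$$K_x(\xi,a)=\mu(\xi)\bar U(a|x)-\theta\,H_2(\xi,a|x).$$
The nonzero product terms are at least $L^{-2}$, and the perturbations are at most $L^{-2}$ in absolute value. So $J_y$ and $K_x$ are nonnegative, and they have the stated marginals.

Finally, (2) minus (3) equals
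$$\varepsilon\Big(U_y\bar V-P+\sum_\eta U_\eta G_2+\sum_\xi H_2V_\xi\Big),$$
which has absolute value at most $4\varepsilon L^2\delta\le\delta$. ∎

### 4.2 The protocol with a dealer

On inputs $x,y$, a dealer independently samples
$$(a^*,b^*)\sim P(\cdot|x,y),\qquad a_0\sim\bar U(\cdot|x),\qquad b_0\sim\bar V(\cdot|y),$$
and a hidden round $T\ge1$ with $\Pr[T=i]=\varepsilon(1-\varepsilon)^{i-1}$. For $i=1,\dots,r$, using fresh randomness, it proceeds as follows.

- **If $i<T$:** draw $(\eta_i,b_i)\sim J_y$, and then draw $a_i\sim U_{\eta_i}(\cdot|x)$.
- **If $i=T$:** draw $b_i\sim\bar V(\cdot|y)$, and set $a_i=a^*$.
- **If $i>T$:** set $b_i=b^*$ and $a_i=a^*$.

Alice starts with $a_0$ and Bob with $b_0$. The dealer releases $b_1,a_1,b_2,a_2,\dots,b_r,a_r$ in that order, giving the $a$'s to Alice and the $b$'s to Bob. A corrupted party may stop the process before any release to the honest party. An honest party outputs its last value.

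If nobody stops, the outputs are $(a^*,b^*)$ except with probability at most $(1-\varepsilon)^{r-1}$.

Say that the corrupted party *stops at $i$* if the honest party's last value has index $i$. Never stopping counts as stopping at $r$. When Alice stops at $i$, she has seen $a_0,\dots,a_i$. When Bob stops at $i$, he has seen at most $b_0,\dots,b_{i+1}$.

An *ideal attack* for Alice knows $x$ but not $y$. At a time of its choice, it does exactly one of the following.

- **Obey.** A pair $(a^*,b^*)\sim P(\cdot|x,y)$ is drawn. The attack learns $a^*$, and the *result* is $b^*$.
- **Play $\xi\in\mathcal X$.** The result is drawn from $V_\xi(\cdot|y)$.

Ideal attacks for Bob are symmetric.

**Lemma 7.** *For every corrupted party there is an ideal attack, which runs that party as a subroutine, with the following property. The pair (simulated view, result) is within statistical distance $rL^2\delta$ of the pair (real view, honest party's output).*

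*Proof.* **Corrupted Bob.** The attack samples $T$, $b_0$, $b_T$ and the pairs $(\eta_i,b_i)$ for $1\le i<T$ as the dealer does. None of this requires $x$. It also samples an independent $\eta_0\sim\nu$. It feeds the $b_i$ to Bob.

If Bob stops at $i<T$, the attack plays $\eta_i$. This is exact, because in the real process $a_i$ is a fresh sample from $U_{\eta_i}(\cdot|x)$. If Bob allows the release of $a_T$, the attack obeys and feeds him $b^*$ from then on. This is also exact.

**Corrupted Alice.** The attack samples $T$, independent $\xi_0\sim\mu$ and $a_0\sim\bar U(\cdot|x)$, and independent pairs $(\xi_i,a_i)\sim K_x$ for $1\le i<T$. It feeds the $a_i$ to Alice. If she stops at $i<T$, it plays $\xi_i$. If she allows the release of $b_T$, it obeys and feeds her $a^*$ from then on.

First suppose Alice always stops at a fixed $i$. We compare the real law of $(a_0,\dots,a_i,b_i)$ with the simulated law of $(a_0,\dots,a_i,\text{result})$. They are equal for $i=0$. For $i\ge1$ there are two cases.

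- *Condition on $T=j<i$.* In both processes $a_0,\dots,a_{j-1}$ are independent samples from $\bar U(\cdot|x)$, by the marginal conditions in Lemma 6. The remaining entries are $a^*,\dots,a^*,b^*$ for an independent sample from $P$. The laws agree.
- *Condition on $T\ge i$.* In both processes $a_0,\dots,a_{i-1}$ are independent samples from $\bar U(\cdot|x)$, and they are independent of the last two entries. The conditional probability of $T=i$ is $\varepsilon$. So the last two entries have law (2) in the real process and law (3) in the simulation.

The two laws are therefore within $\ell_1$-distance $L^2\delta$.

For a general Alice, fix her coins. The event that she stops at $i$ is determined by $a_0,\dots,a_i$. Restrict the two laws for index $i$ to that event, and sum over $i$. ∎

### 4.3 Removing the dealer

We use the share-generation method of [GHKL].

**Proposition 8.** *Suppose the standard system satisfies the hypotheses of Lemma 6, where $L$ and $r$ are polynomial in $n$ and the matrices $P,G,H$ are efficiently computable. Then $f$ has a protocol whose error in the definition of full security is at most*
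$$(1-\varepsilon)^{r-1}+rL^2\delta+\mathrm{negl}(n).$$

*Proof.* The parties sample $a_0$ and $b_0$ locally. They then compute, with abort, the following functionality **Setup**.

Setup samples the dealer's other values, encodes them as fixed-length strings, and splits each into two XOR shares. It signs every share, together with its position and holder, under a fresh key. Each party receives its own signed shares and the verification key.

To release a value to one party, the other party sends its signed share. If Setup aborts, or if a share is missing or invalid, the honest party outputs its last value.

By composition, we may treat Setup as an ideal call. The simulator reads the input that the adversary submits to Setup. It generates a key and returns uniformly random signed shares, which have exactly the real distribution. It then runs the ideal attack of Lemma 7 on the submitted input.

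- To deliver a value $v$, it signs and sends the XOR of $v$ with the adversary's share.
- It treats an abort of Setup as stopping at $0$, and a missing or invalid share as a stop.
- To obey, it sends the submitted input to the trusted party.
- To play a move, it sends that move to the trusted party. In the standard system every move is an input.

Unless the adversary forges a signature, the real execution is the dealer process. Lemma 7 and the correctness bound finish the proof. ∎

## 5. Proofs of Theorems 1 and 2

### 5.1 A secure protocol gives a splitting

Take any $r$-round protocol, and sample both parties' coins. In this section, $a_i$ is Alice's output if Bob follows the protocol through round $i$ and is then silent. Define $b_i$ symmetrically. As in Cleve's argument, the parties have the following choices.

- Alice, by rushing, can compute $a_i$ before sending her round-$i$ message. By falling silent before or after that message, she chooses whether Bob outputs $b_{i-1}$ or $b_i$.
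- Bob can compute $b_{i-1}$ and then choose whether Alice outputs $a_{i-1}$ or $a_i$.

Let $Q_{i,j}$ be the matrix with entries $\Pr[a_i=a,\ b_j=b\mid x,y]$. Then
$$Q_{r,r}=Q_{0,0}+\sum_{i=1}^r(Q_{i,i}-Q_{i,i-1})+\sum_{i=1}^r(Q_{i,i-1}-Q_{i-1,i-1}). \tag{5}$$

Let $\delta$ bound the difference between the real and ideal probabilities of any value of the honest outputs, both in the honest execution and under the attacks below. For a fully secure protocol, one negligible $\delta$ suffices, since the parameters of the attacks can be supplied as auxiliary input.

Fix $x,i,a$ and consider two attacks by Alice. The first always chooses $b_{i-1}$. The second chooses $b_i$ if $a_i=a$, and $b_{i-1}$ otherwise. As functions of $(y,b)$, the two laws of Bob's output differ by exactly row $(x,a)$ of $Q_{i,i}-Q_{i,i-1}$.

The simulators of these attacks submit inputs with some distributions $s,s'$, which do not depend on $y$. That row is therefore within $2\delta$ of $(s'-s)^{\mathsf T}P_B$. Symmetrically, every column of $Q_{i,i-1}-Q_{i-1,i-1}$ is within $2\delta$ of $P_A(t'-t)$ for some distributions $t,t'$ on $Y$.

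The outputs $a_0$ and $b_0$ are computed without communication. So row $(x,a)$ of $Q_{0,0}$ is $\Pr[a_0=a\mid x]$ times the law of $b_0$. That law is within $\delta$ of a convex combination of the rows of $P_B$. Finally, $\|Q_{r,r}-P\|\le\delta$.

Substituting in (5) gives matrices $G,H$ with
$$\|G\|,\|H\|\le r+1,\qquad \|P-P_AG-HP_B\|\le(4r+2)\delta. \tag{6}$$

**Proof of Theorem 2.** Necessity is (6).

For sufficiency, choose a polynomial $L(n)$ large enough for Lemma 6. Compute $G,H$ minimizing $\|P-P_AG-HP_B\|$ subject to $\|G\|,\|H\|\le L$. This is a polynomial-size linear program, and by hypothesis its value is negligible. Apply Proposition 8 with $r=\lceil n/\varepsilon\rceil+1$. ∎

### 5.2 Proof of Theorem 1

**Condition 2 implies condition 1.** By Lemma 5, the standard system splits. Apply Proposition 8 with $\delta=0$ and constant $\varepsilon$. The error is $2^{-\Omega(r)}+\mathrm{negl}(n)$, which is negligible for $r=\omega(\log n)$.

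**Condition 1 implies condition 2.** If the rank identity fails, then $P$ has positive distance from the linear space of matrices $P_AG+HP_B$. By (6), $\delta=\Omega(1/r)$.

**Condition 1 implies condition 3.** This is the usual simulation argument [DHR, HP]. A deviating player is an adversary whose auxiliary input is its type and whose output is its action. Its simulator is a strategy in the mediated game. There are finitely many types and actions, so the two expected payoffs differ negligibly. The simulator gains nothing over obeying, so the deviation gains at most a negligible amount.

**Condition 3 implies condition 2.** Suppose the rank identity fails. By Lemma 5, there are $\alpha,\beta$ with $\alpha^{\mathsf T}P_A=0$, $P_B\beta=0$ and
$$\gamma:=\mathbb E[\alpha(x,a)\beta(y,b)]\ne0,$$
where $x,y$ are independent and uniform and $(a,b)\sim P(\cdot|x,y)$. Scale $\alpha,\beta$ to have dyadic entries in $[-1,1]$.

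Consider the following game. The types are $(x,\sigma)$ and $(y,\tau)$, where $\sigma,\tau\in\{-1,1\}$ and all four coordinates are independent and uniform. The action sets are $A$ and $B$, and
$$u_{\rm Alice}=\sigma\,\beta(y,b),\qquad u_{\rm Bob}=\tau\,\alpha(x,a).$$
Since $P_B\beta=0$, every strategy of Alice earns $0$ against an obedient Bob. The same holds for Bob. So obeying $f$ is an equilibrium.

Suppose an $r$-round cheap-talk profile reproduces $f$ within statistical distance $\delta$ on every type profile. Run it on uniform types, and write $\alpha_i=\alpha(x,a_i)$ and $\beta_i=\beta(y,b_i)$. Both honest payoffs are at most $2\delta$. Also $|\mathbb E\beta_r|\le2\delta$ and $|\mathbb E[\alpha_r\beta_r]-\gamma|\le2\delta$. As in (5),
$$\mathbb E[\alpha_r\beta_r]=\mathbb E\alpha_0\,\mathbb E\beta_0+\sum_{i=1}^r\mathbb E[\alpha_i(\beta_i-\beta_{i-1})]+\sum_{i=1}^r\mathbb E[\beta_{i-1}(\alpha_i-\alpha_{i-1})]. \tag{7}$$

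In each deviation below, the deviator runs its machine on a freshly drawn uniform type. The underlying execution is then independent of its true sign.

- Alice chooses $b_i$ with probability $(1\pm\sigma\alpha_i)/2$, and $b_{i-1}$ otherwise. She earns $\pm\frac12\mathbb E[\alpha_i(\beta_i-\beta_{i-1})]$.
- Bob chooses $a_i$ with probability $(1\pm\tau\beta_{i-1})/2$, and $a_{i-1}$ otherwise. He earns $\pm\frac12\mathbb E[\beta_{i-1}(\alpha_i-\alpha_{i-1})]$.
- Alice stays silent for one value of $\sigma$, and runs to the end for the other. She earns $\pm\frac12(\mathbb E\beta_0-\mathbb E\beta_r)$.

If $w$ is the largest of these payoffs, then (7) gives $|\gamma|-2\delta\le(2w+2\delta)+4rw$. Some efficient deviation therefore gains at least
$$\frac{|\gamma|-4\delta}{4r+2}-2\delta .$$
For polynomial $r$ and negligible $\delta$, this is not negligible. ∎

## 6. Solitary output: proof of Theorem 3

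For each $z$, the matrices $P^z,U^z,V^z$ form a system in the sense of Section 3, because the moves $x\in X$ and $y\in Y$ are admissible. Admissibility of a move is decided by a linear program, and splitting by a system of linear equations.

### 6.1 Necessity

Take a fully secure $r$-round protocol, with negligible error $\delta$ for the attacks below, and fix $z$. Let $a_i$ be Carol's output when Bob falls silent after round $i$. Let $b_i$ be her output when Alice does. Let $b_{-1}$ be defined like $b_0$, but with fresh coins for Carol. Then $b_{-1}$ is independent of $a_0$.

Define $Q_{i,j}$ as before. We have $a_r=b_r$, so $\|Q_{r,r}-P^z\|\le\delta$.

Fix $x$. By security against Alice alone, the law of each $b_i$, as a function of $y$, is within $\delta$ of a convex combination of the $V_{x'}$ with $x'\in X$.

For $0\le i\le r$, Alice and Carol together can compute $a_i$ and then obtain their choice of $b_i$ or $b_{i-1}$. For $i\ge1$, they rush and let Alice fall silent after or before round $i$, while Carol continues honestly. For $i=0$, Alice stays silent and they keep or redraw Carol's coins.

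Fix $a$ and consider two attacks, each of which outputs the value it obtains. The first takes $b_i$ if $a_i=a$, and $b_{i-1}$ otherwise. The second makes the opposite choice.

With its inputs and coins fixed, a simulator for this coalition submits some $(x',z')$ and outputs a function of the answer. In other words, it is an Alice-move. (Map any output outside $O$ to a fixed element of $O$.) So the output laws of the two attacks are within $O(\delta)$ of mixtures $s$ and $s'$ of moves, and these mixtures do not depend on $y$.

The average of the two output laws equals the average of the laws of $b_i$ and $b_{i-1}$. Thus $(s+s')/2$ satisfies (1) up to $O(\delta)$, for some $\lambda$.

Hoffman's bound [Hof] states that the distance from a point to a fixed nonempty polyhedron is at most a constant times the largest violation of its defining constraints. Hence $(s+s')/2$ is within $O(\delta)$ of an exact solution of (1). It follows that $s$ puts mass $O(\delta)$ on inadmissible moves.

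Row $(x,a)$ of $Q_{i,i}-Q_{i,i-1}$ is the output law of the first attack minus the law of $b_{i-1}$. It is therefore within $O(\delta)$ of the row space of $V^z$.

Symmetrically, for $i\ge1$, Bob and Carol can compute $b_{i-1}$ and then choose between $a_{i-1}$ and $a_i$. So each column of $Q_{i,i-1}-Q_{i-1,i-1}$ is within $O(\delta)$ of the column space of $U^z$. Each row of $Q_{0,-1}$ is a multiple of the law of $b_0$, and so is within $\delta$ of the row space of $V^z$.

Use (5) with $Q_{0,0}=Q_{0,-1}+(Q_{0,0}-Q_{0,-1})$. It shows that $P^z$ is within $O(r\delta)$ of the fixed linear space of matrices $U^zG+HV^z$. Since $r\delta\to0$, it lies in that space.

### 6.2 Sufficiency

**Choice of decoys.** Fix $z$. By averaging solutions of (1), obtain a rational solution $(s,\lambda)$ whose $s$ is positive on every admissible move. Put $\rho=1/(2|X|)$. Let $\mu$ be $\rho s$ plus the extra mass $1/|X|-\rho\lambda(x)$ on each $x\in X$.

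Then $\mu$ is a strictly positive distribution on the admissible moves, and $\bar V(\cdot|y)$ is the law of $f(x',y,z)$ for uniform $x'$. Choose $\nu$ symmetrically. Apply Lemma 6 with $\delta=0$ and one constant $L$ for all $z$, so that $\varepsilon$ does not depend on $z$. Take $r=n$.

**Protocol.** Let $x_0,y_0$ be default inputs. A party *fails* if it does not broadcast a required share with a valid signature.

1. The parties compute Setup with identifiable abort. It runs the dealer process for the system of $z$, and splits every $a_i$ and $b_i$ into three signed XOR shares, one per party. Bob's share of $a_0$ and Alice's share of $b_0$ are given to everyone, and these two values count as released.
2. Values are released in the dealer's order until someone fails. To release $b_i$, Alice broadcasts her share of it. To release $a_i$, Bob broadcasts his share of it.
3. If Bob fails, or if all releases finish, Alice *opens* the last released $a_i$ by broadcasting her share of it. If Alice fails, during a release or an opening, and Bob has not failed, then Bob opens the last released $b_i$.
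4. Carol outputs the opened value. If both others fail, she samples $f(x_0,y_0,z)$.

If Setup aborts naming Bob, then Alice and Carol compute $f(x,y_0,z)$ for Carol, with abort. If that also aborts, Carol samples $f(x_0,y_0,z)$. The case in which Alice is named is symmetric. If Carol is named, everyone halts.

**Security.** The simulator reads the inputs submitted to Setup and generates the signing key. We disregard the negligible probability of forgery.

The corrupted parties' Setup outputs reveal at most $a_0$ or $b_0$, and in that case the revealed value depends only on their own inputs. So these outputs can be simulated without calling the trusted party. If Setup aborts, the simulator forwards the inputs used in the fallback computation, with defaults for eliminated parties. Otherwise there are three cases.

*Carol is honest.* Her shares mask every value. So the choice of which value is opened is independent of the values and of the honest inputs. The law of $b_i$ is a mixture of $f(x,y,z)$ and $f(x',y,z)$ for uniform $x'$, with weights depending only on $i$. The simulator reproduces it by submitting $x$ or a uniform input for Alice.

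If Bob is corrupted, $a_i$ is handled symmetrically. If Bob is honest, the only $a_i$ that can be opened is $a_r$, which is the true output except with negligible probability. The default output occurs only when both Alice and Bob are corrupted, and the simulator then submits $x_0,y_0$.

*Only Carol is corrupted.* She lacks a share of every value except $a_r$. That value is the true output except with negligible probability.

*Alice and Carol are corrupted.* (The case of Bob and Carol is analogous.) They learn $a_0,\dots,a_i$, where $i$ is the index at which Alice stops, and afterwards at most $b_i$. Bob's shares mask all other values.

The simulator runs the ideal attack of Lemma 7. To obey, it submits $(x,z)$ and sets $a^*=b^*$ to the answer. To play $(x',z',\varphi)$, it submits $(x',z')$ and applies $\varphi$ to the answer. In either case it knows the result, and it can open that result as $b_i$ by choosing Bob's share. Bob has no output, so Lemma 7 shows that the simulation is correct. ∎

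## 7. Half of the parties corrupted: proof of Theorem 4

The reduction to balanced partitions follows the approach of [ABMO] for Boolean functions. For necessity, two parties can emulate the two halves of any partition, and Theorem 1 applies.

For sufficiency, Setup samples one output vector. For each balanced partition, it runs the dealer process with $r=n$, taking $(a^*,b^*)$ to be the two halves of that vector.

Each value intended for a half $S$ is written as $v'\oplus v''$, with $v'$ uniform. The part $v''$ is XOR-shared among $S$. The part $v'$ is shared among all parties with threshold $k+1$, except that it is public for values of index $0$. Each party's true output is also masked by a pad given to that party, and the masked vector is shared with threshold $k+1$. All shares are signed.

If Setup aborts, the named party is assigned its default input. The other $2k-1$ parties have an honest majority and run a fully secure protocol.

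Otherwise the parties run the dealer processes one after another. They release a value by broadcasting their shares of $v'$. At the end they reconstruct the masked output vector.

If any reconstruction receives fewer than $k+1$ valid shares, then exactly $k$ parties are corrupted and all of them have failed. The remaining half is honest. Its members privately pool their shares of the last value released to that half, and output their components.

A coalition of fewer than $k$ parties cannot block a reconstruction. It lacks a share of every $v''$, so it sees only its own final outputs, and simulation is immediate.

A coalition $S$ of size $k$ sees only the values intended for $S$, followed by its final outputs. Blocking any reconstruction amounts to stopping the dealer process of the partition $\{S,S^c\}$. The ideal attack of Lemma 7 for that partition simulates this, as in Proposition 8. If the final reconstruction is reached, then except with negligible probability the attack has already obeyed, so it knows the outputs of $S$. ∎

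## 8. What remains open

For finite two-party functionalities, Cleve's attack is the only obstruction to full security. Assuming that the players are rational rather than malicious removes none of this obstruction, unless the class of games is restricted.

We do not settle super-polynomial domains. We also do not settle multiparty computation with a strict majority corrupted, beyond Theorem 3. There a coalition may see the backup values of several subsets at once, so correlations between decoys are no longer hidden from it.
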